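\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{othm}{Theorem}
\renewcommand{\theothm}{\Alph{othm}}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Learning symmetric $k$-juntas in time $n^{O(k^{0.263})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a symmetric boolean function of $k$ variables, unless it is constant or a
parity, has a non-zero Fourier coefficient of order between $1$ and $k^{0.2625+o(1)}$.
Symmetric $k$-juntas can therefore be learned from uniform examples in time
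$n^{O(k^{0.263})}\poly(2^k)$. The best earlier bounds on the order were $O(k^{0.525})$ in
general~\cite{ST} and $O(k^{1/3}\log^{2/3}k)$ for balanced functions~\cite{SW}. Our exponent
is half the exponent for primes in short intervals, so the Riemann hypothesis lowers it to
$1/4+o(1)$. A second, short argument bounds the order by five times the largest prime gap
below $k$, which is $O(\log^2k)$ under Cram\'er's conjecture. The earlier general bound does
not go below $\sqrt k$ under any hypothesis on prime gaps.
\end{abstract}

\section{Introduction}

A boolean function of $n$ variables is a $k$-junta if at most $k$ of the variables affect its
value. The junta problem of Blum and Langley~\cite{BL} is to recover such a function from its
values at uniformly random points. Trying every set of $k$ variables takes time about $n^k$.
Mossel, O'Donnell and Servedio~\cite{MOS} lowered this to about $n^{0.7k}$, and
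G.~Valiant~\cite{Val} to about $n^{0.6k}$. No algorithm with exponent $o(k)$ is known.

Much more can be done when the junta is symmetric in its relevant variables. The
Fourier-based algorithm of~\cite{MOS}, recalled in Section~\ref{sec:prelims}, then takes time
about $n^{\tau(k)}$, where $\tau(k)$ is the answer to the following question.
\begin{quote}
If a symmetric boolean function of $k$ variables is neither constant nor a parity, how high
can the lowest positive order of a non-zero Fourier coefficient be?
\end{quote}

The first bounds were $2k/3$ in~\cite{MOS} and $3k/31$ in~\cite{LMMV}. Kolountzakis, Markakis
and Mehta~\cite{KMM} (see also~\cite{KLMMV}) proved $\tau(k)=O(k/\log k)$ and suggested that
$\tau(k)$ might be bounded. Shpilka and Tal~\cite{ST} proved $\tau(k)=O(\Gamma(k)+\sqrt k)$,
where $\Gamma(k)=O(k^{0.525})$ is the largest gap between primes up to $k$. For balanced
functions the question amounts to that of von zur Gathen and Roche~\cite{GR} on the degree of
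symmetric boolean functions. There Sun and Wang~\cite{SW} recently obtained
$O(k^{1/3}\log^{2/3}k)$, with no use of prime gaps. As they point out, their deduction does
not cover unbalanced functions.

We prove two bounds, each for all large $k$ and all functions, balanced or not.
\begin{itemize}
\item If intervals of length $x^\theta$ near $x$ always contain a positive proportion of the
expected number of primes, then $\tau(k)\le k^{\theta/2+o(1)}$ (Theorem~\ref{th:main}).
Unconditionally this gives $\tau(k)\le k^{0.2625+o(1)}$, and on the Riemann hypothesis it
gives $\tau(k)\le k^{1/4+o(1)}$.
\item $\tau(k)\le5\Gamma(k)$ (Theorem~\ref{th:gap}). This removes the term $\sqrt k$
from~\cite{ST}. Under Cram\'er's conjecture it gives $\tau(k)=O(\log^2k)$, and learning in
time $n^{O(\log^2k)}\poly(2^k)$.
\end{itemize}
The first bound comes from a theorem on polynomials whose values at $0,\dots,k$ are integers
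of size up to $\exp(k^\gamma)$, for a small $\gamma>0$. Their degree is either very small or
at least $k-k^{\theta/2+o(1)}$ (Theorem~\ref{th:poly}). This also improves the exponent $1/3$
of~\cite{SW} in the problem of von zur Gathen and Roche. For values in $\{0,\dots,k\}$, a
dichotomy between degree at most $1$ and degree $k-o(k)$ was proved by Cohen, Shpilka and
Tal~\cite{CST}. We do not prove that $\tau(k)$ is bounded.

\subsection*{Techniques}
As in~\cite{KMM}, we must show that a polynomial of degree at most $k-t$ with values in
$\{-1,0,1\}$ on $\{0,\dots,k\}$ is constant. Suppose a polynomial of this degree vanishes near
both ends of the interval, and let $j$ be the first point where it does not. A prime within
$O(t)$ of $k-j$ gives a contradiction by Lucas' theorem. This proves the bound $5\Gamma(k)$.

The main work is to cross a prime gap of length nearly $t^2$. Shifting the polynomial and
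multiplying it by powers of the variable produces almost $t^2$ further polynomials, of nearly
the same degree and with moderate integer values. A zero estimate shows that, after a suitable
difference operator is applied, these have almost full rank on their support. Siegel's lemma
then yields a combination supported on a prescribed Cantor-like set. But no polynomial of
degree at most $k-t/4$ with moderate values can be supported there. Primes dividing the
binomial coefficients let us cut it down to shorter and shorter blocks, until nothing is left.

Several ingredients come from elsewhere. The reduction to a polynomial and its periodicity
modulo primes are from~\cite{KMM}, and the use of primes near $k$ goes back to~\cite{GR}.
Linear recurrences and their small integer annihilators were used in this problem
in~\cite{SW}, near the middle of the interval. The determinant in Lemma~\ref{lm:recurrent} is
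a Casoratian, used in the same way as the folded Wronskian in~\cite{GK}. The primes for the
short blocks are supplied by an equidistribution theorem from~\cite{MRSTT}.

\section{Preliminaries}
\label{sec:prelims}

\subsection*{Symmetric Juntas}
A function $f:\{0,1\}^k\to\{0,1\}$ is symmetric if $f(x)$ depends only on the number of ones
in $x$. We write $f_j$ for its value on inputs with $j$ ones. We call $f$ \emph{trivial} if
the sequence $f_0,\dots,f_k$ is constant or alternating, that is, if $f$ is a constant, the
parity function or its complement. A symmetric $k$-junta is a $k$-junta that is symmetric in
its relevant variables.

\subsection*{Fourier-based Learning}
The Fourier coefficient of $f$ at $S\subseteq\{1,\dots,k\}$ is
$\widehat f(S)=2^{-k}\sum_xf(x)(-1)^{\sum_{i\in S}x_i}$, and its order is $|S|$. Thus
$\tau(k)$ is the least $t$ such that each non-trivial symmetric $f$ has $\widehat f(S)\ne0$
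for some $S$ with $1\le|S|\le t$.

The learner receives independent examples $(x,f(x))$, with $x$ uniform in $\{0,1\}^n$, and
must identify $f$ with probability at least $1-\delta$. Any one Fourier coefficient of a
$k$-junta can be found exactly by sampling, and the non-zero ones involve only relevant
variables. By symmetry, the lowest positive order with a non-zero coefficient reveals all the
relevant variables. Trivial functions are learned by Gaussian elimination. This gives the
following.

\begin{fact}[\cite{MOS,KMM}]\label{fact:learn}
If $\tau(k')\le t$ for all $k'\le k$, then symmetric $k$-juntas can be learned in time
$n^t\,\poly(2^k,n,\log(1/\delta))$.
\end{fact}

\subsection*{Primes in Short Intervals}
Let $\Gamma(k)$ be the least integer such that any $\Gamma(k)$ consecutive integers in $[1,k]$
include a prime. Cram\'er's conjecture~\cite{Cr} is that $\Gamma(k)=O(\log^2k)$.

Call $\theta\in(0,1)$ \emph{admissible} if, for some constant $C$ and all large $x$,
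\[
\pi(x)-\pi(x-x^\theta)\ge\frac{x^\theta}{C\log x}.
\]
Every $\theta>0.525$ is admissible, by the lower bound with which Baker, Harman and
Pintz~\cite{BHP} prove their theorem. A preprint of Li~\cite[Theorem 2]{Li} extends this to
$\theta>0.52$, and the Riemann hypothesis extends it to $\theta>1/2$. (A proof of the Riemann
hypothesis was announced by Alp\"oge in November 2026; see the account in~\cite[\S6.2]{Guo}.
We rely neither on that announcement nor on~\cite{Li}.)

\section{Main Section}

\subsection{An Equivalent Formulation}

The degree of a sequence $y$ on $\{0,\dots,K\}$ is the degree of its interpolating polynomial.
The \emph{depth} of a point $j\in\{0,\dots,K\}$ is $\min(j,K-j)$.

\begin{lemma}[\cite{LMMV,KMM}]\label{lm:equiv}
Let $f$ be symmetric, with all Fourier coefficients of orders $1,\dots,t$ equal to $0$, where
$t<k$. Then $P(j)=(-1)^j(f_{j+1}-f_j)$, $0\le j\le k-1$, has values in $\{-1,0,1\}$ and degree
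at most $k-1-t$. If $P$ is constant then $f$ is trivial.
\end{lemma}
\begin{proof}
Fixing $t$ variables does not change the mean of $f$, so $\sum_j\binom{k-t}{j}f_{i+j}$ is the
same for $i=0,\dots,t$. Subtracting consecutive sums shows that the $(k-t)$-th difference of
$P$ vanishes at $0,\dots,t-1$. The last claim is immediate.
\end{proof}

The $K$-th difference of a polynomial of degree less than $K$ is zero. So a sequence $y$ on
$\{0,\dots,K\}$ of degree at most $K-t$ satisfies
\begin{equation}\label{moments}
\sum_{j=0}^K(-1)^j\binom Kj q(j)\,y(j)=0\qquad\text{for all polynomials $q$ with $\deg q<t$.}
\end{equation}

\subsection{A bound of $5\Gamma(k)$}

\begin{theorem}\label{th:gap}
For all large $k$ we have $\tau(k)\le5\Gamma(k)$.
\end{theorem}
\begin{proof}
Write $\Gamma=\Gamma(k)=o(k)$ and $K=k-1$. Let $P$ have degree at most $K-5\Gamma$ and values
in $\{-1,0,1\}$ on $\{0,\dots,K\}$. We must show that $P$ is constant.

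Choose primes $p\in(K-3\Gamma,K-2\Gamma]$ and $p'\in(K-2\Gamma,K-\Gamma]$. The polynomial $P$
is an integer combination of the $\binom Xi$ with $i<p$, so $P(j+p)\equiv P(j)\pmod p$. Hence
$P(j+p)=P(j)$ for $0\le j\le K-p$, and the same holds for $p'$. Put $s=p'-p$, $K'=K-s$, and
$y(j)=P(j+s)-P(j)$ for $0\le j\le K'$. The two periodicities give $y(j)=y(j+p)=0$ for
$0\le j\le K-p'$. Thus $y$ vanishes at all depths up to $\Gamma$. Also $|y|\le2$ and
$\deg y\le K'-3\Gamma$.

Suppose $y\ne0$. Let $j_0$ be a point of its support of least depth $w$, so that $w>\Gamma$.
If $K'-2w<3\Gamma$, the support has at most $3\Gamma$ points. Then \eqref{moments} fails for a
$q$ that vanishes at all of them except $j_0$.

Otherwise take a prime $r\in(K'-w-\Gamma,K'-w]$, and note that $r>K'/2$. By Lucas' theorem,
$r\nmid\binom{K'}j$ exactly when $j$ has depth at most $K'-r$. At most $2\Gamma$ points of the
support have this property, and $j_0$ is one of them. Let $q(j)=\prod(j-j')$, the product
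being over the others. Points of the support differ by at most $K'-2w<r$, so $r\nmid q(j_0)$.
Reducing \eqref{moments} modulo $r$ gives $r\mid y(j_0)$, which is impossible.

So $y=0$. This means that $P(X+s)=P(X)$ identically, and $P$ is constant.
\end{proof}

\subsection{A bound of $k^{\theta/2+o(1)}$}

We now come to the main result.

\begin{theorem}\label{th:main}
Let $\theta$ be admissible and $\xi>0$. For all large $k$, every non-trivial symmetric boolean
function of $k$ variables has a non-zero Fourier coefficient of order at least $1$ and at most
$k^{\theta/2+\xi}$.
\end{theorem}

By Lemma~\ref{lm:equiv}, it follows from the case $H=1$ of the next statement, applied with
$k-1$ in place of $k$ and a smaller $\xi$.

\begin{theorem}\label{th:poly}
Let $\theta$ be admissible and $\xi>0$. There is $\gamma>0$ such that the following holds for
all large $k$. Suppose that $P$ has degree at most $k-k^{\theta/2+\xi}$, and that
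$P(0),\dots,P(k)$ are integers of absolute value at most $H$, where $1\le H\le\exp(k^\gamma)$.
Then $\deg P\le3\log H/\log k$.
\end{theorem}

The proof takes the rest of the section. We may assume $\xi<\min(\theta,1-\theta)/2$.

\medskip
\noindent{\bf Notation.}\\
1. The letter $C$ denotes positive constants, not always the same, which depend at most on
$\theta$ and $\xi$. We assume throughout that $k$ is large in terms of $\theta$ and $\xi$. The
length of an interval of integers is its number of elements.\\
2. We put
\begin{gather*}
t=\lceil k^{\theta/2+\xi}\rceil,\qquad W=\lceil10k^\theta\rceil,\qquad
A=\lfloor k^{\xi/3}\rfloor,\\
M=\lceil3/\xi\rceil+3,\qquad\gamma=\frac{\xi}{24M+120},\qquad Q=\lceil k^\gamma\rceil.
\end{gather*}
The powers of $Q$ below absorb logarithms and other small losses. They are harmless because
$Q^{3M+15}\le\sqrt A$.

\bigskip
\noindent{\bf Sets that cannot support a polynomial.}

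We shall use the following case of \cite[Proposition 1.12(ii)]{MRSTT}, numbered as in the
arXiv version.

\begin{othm}[Matom\"aki, Radziwi\l\l, Shao, Tao, Ter\"av\"ainen]\label{th:equid}
Let $Y\ge2$, and let $x_1,x_2$ be real numbers of size $O(\exp(\log^{5/4}Y))$. For every
smooth $\ZZ^2$-periodic function $\Phi$ on $\RR^2$ and every $a>0$,
\[
\sum_{\substack{Y\le p\le2Y\\ p\ \mathrm{prime}}}\Phi\Bigl(\frac{x_1}p,\frac{x_2}p\Bigr)
=\int_Y^{2Y}\Phi\Bigl(\frac{x_1}v,\frac{x_2}v\Bigr)\frac{dv}{\log v}
+O_a\Bigl(\frac{\|\Phi\|_{C^3}\,Y}{\log^aY}\Bigr).
\]
\end{othm}

It provides primes that divide a numerator, but no denominator, in the products
$\prod(K+1-j)/j$ that relate nearby binomial coefficients.

\begin{lemma}\label{lm:primes}
Fix a constant $C_1$ depending only on $\theta$ and $\xi$. Suppose that $k/2\le K\le k$, that
$j_0\ge0$, and that
\[
t/20\le L/2\le Z\le W,\qquad Z\le L\log^{C_1}k,\qquad j_0+L/2\le K/2.
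\]
Then at least $L/(C\log k)$ primes $p\ge Z$ have both of the following properties:
\begin{itemize}
\item[(i)] $p\mid K+1-j$ for some integer $j\in[j_0+L/4,\,j_0+L/2]$;
\item[(ii)] $p$ divides no integer in $(j_0,\,\min(j_0+Z,K/2)]$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $x=K+1-j_0-L/2>K/2$. Property (i) says that $p$ has a multiple in $[x,x+L/4]$. Let
$D=\min(j_0,K-2j_0)$, and write $\|\cdot\|$ for the distance to the nearest integer.

If $D\le10^6Z$, put $Y=10^7Z$ and $\psi=1$. In this case (i) implies (ii) for $p\ge Y$.
Indeed, either all the integers in (ii) are less than $Y$, or each of them differs from each
integer in $[x,x+L/4]$ by a positive amount less than $Y$.

If $D>10^6Z$, put $Y=100Z$. Fix a smooth $1$-periodic function $\psi$ with values in $[0,1]$,
equal to $0$ for $\|v\|\le1/100$ and to $1$ for $\|v\|\ge1/50$. In this case
$\psi(j_0/p)\ne0$ implies (ii) for $p\ge Y$.

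In both cases let $\eta=L/(8Y)\le1/400$. Let $\phi$ be a smooth $1$-periodic function with
values in $[0,1]$, supported in $[-\eta,0]+\ZZ$, with mean at least $\eta/2$ and with
$\|\phi\|_{C^3}\le C\eta^{-3}$. For $p\le2Y$, $\phi(x/p)\ne0$ implies (i). So it is enough to
bound $\sum_p\phi(x/p)\psi(j_0/p)$ from below. Since $1/\eta$ is at most a fixed power of
$\log k$, we can make the error term in Theorem~\ref{th:equid} $o(L/\log k)$. Put $U=x/(2Y)$,
which tends to infinity, and $\beta=j_0/x\in[0,1)$. By a change of variable, the main term is
at least
\begin{equation}\label{mainterm}
\frac{Y^2}{x\log2Y}\int_U^{2U}\phi(v)\,\psi(\beta v)\,dv.
\end{equation}

We claim that $\psi(\beta v)=1$ on all of $[a-\eta,a]$ for at least $U/3$ integers
$a\in[U+1,2U]$. This is clear in the first case. In the second case $x-j_0\ge D/2$, so
$\|\beta\|\ge D/(2x)\ge2500/U$. The least positive integer $i$ with $i\|\beta\|\ge1/8$ then
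satisfies $\|i\beta\|\ge1/8$ and $i\le U/20000+1$. For every $a$, one of $\|\beta a\|$ and
$\|\beta(a+i)\|$ is at least $1/16$, and the claim follows. The integral in \eqref{mainterm}
is thus at least $U\eta/6$, and \eqref{mainterm} is at least $L/(96\log2Y)$.
\end{proof}

The next lemma contains all the arithmetic of the proof.

\begin{lemma}\label{lm:cantor}
Let $k/2\le K\le k$. There is a random set $E\subseteq\ZZ$, containing each integer with
probability at least $k^{-\gamma/4}$, all of whose outcomes have the following property. Let
$y$ be a non-zero integer sequence on $\{0,\dots,K\}$ with $|y|\le e^t$ and $\deg y\le K-t/4$.
Let $j_0$ be the least depth of a point in its support. Then some point of the support has its
depth in $[j_0,j_0+W]\setminus E$.
\end{lemma}
\begin{proof}
Put $s=\lfloor t/10\rfloor$, $B=\lceil\log^3k\rceil$ and $C_0=\lceil8/\gamma\rceil$. Define
\[
g_1=\lfloor W/B\rfloor,\qquad g_{i+1}=\max\bigl(s,\lfloor g_i/B^{C_0}\rfloor\bigr),\qquad
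L_i=Bg_i,
\]
and stop at the first index $u$ with $g_u=s$. Then $u\le2+\log k/(C_0\log B)$. Choose
independent uniform residues $a_i$ modulo $L_i$, and let
\[
E=\{j:\ (j-a_i)\bmod L_i\in[0,g_i)\ \text{ for }i=1,\dots,u\}.
\]
Each integer lies in $E$ with probability $B^{-u}\ge k^{-\gamma/4}$.

Suppose that the property fails for some $y$. We first fold the interval in half. Put
$\lambda_j=j(K-j)$, and for $0\le j<K/2$ consider the two sequences
\[
(-1)^j\bigl(y(j)+(-1)^Ky(K-j)\bigr)\quad\text{and}\quad
(-1)^j(K-2j)\bigl(y(j)-(-1)^Ky(K-j)\bigr).
\]
If $K$ is even, give them the values $(-1)^{K/2}y(K/2)$ and $0$, respectively, at $K/2$. One
of the two is non-zero at $j_0$; call it $z$. Taking $q(j)=\lambda_j^a$ or
$q(j)=(K-2j)\lambda_j^a$ in \eqref{moments} gives
\begin{equation}\label{folded}
\sum_{j_0\le j\le K/2}\binom Kj\lambda_j^a\,z(j)=0\qquad(0\le a<s).
\end{equation}
Moreover $|z|\le2Ke^t$, and the support of $z$ within $[j_0,j_0+W]$ lies in $E$. In particular
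$j_0\in E$, so $z$ vanishes on $[j_0+g_i,\,j_0+L_i/2]$ for every $i$.

Let $z_0=z$, and let $z_i$ be the restriction of $z$ to $[j_0,j_0+g_i)$, extended by zero. We
show by induction on $i$ that $z_i$ satisfies \eqref{folded}. The support of $z_{i-1}$ lies in
$[j_0,j_1]$, where $j_1=K/2$ if $i=1$, and $j_1=\min(j_0+g_{i-1},K/2)$ if $i>1$. If
$j_1\le j_0+L_i/2$, then $z_i=z_{i-1}$ and there is nothing to prove.

Otherwise there are at least $L_i/(C\log k)$ primes $p\ge t/20$ that divide $K+1-j$ for some
$j\in[j_0+L_i/4,j_0+L_i/2]$ and divide no integer in $(j_0,j_1]$. For $i>1$ this is
Lemma~\ref{lm:primes} with $Z=g_{i-1}$. For $i=1$ take the primes among the numbers $K+1-j$
themselves. They exceed $K/2$, and there are enough of them because $L_1/4\ge k^\theta$ and
$\theta$ is admissible.

For $j_0\le j\le j_1$, the ratio
\[
\kappa_j=\binom Kj\Big/\binom K{j_0}=\prod_{j_0<l\le j}\frac{K+1-l}{l}
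\]
is $p$-integral at each of these primes. It is divisible by $p$ when $j>j_0+L_i/2$, and hence
on the support of $z_{i-1}-z_i$. Since $z_{i-1}$ satisfies \eqref{folded}, each of these
primes divides the integer
\[
I_a=\Bigl(\prod_{j_0<l<j_0+g_i}l\Bigr)\sum_j\kappa_j\lambda_j^a\,z_i(j)\qquad(0\le a<s).
\]
The product of the primes is at least $\exp(L_i/C)\ge\exp(g_i\log^3k/C)$. On the other hand
\[
|I_a|\le g_i\cdot K^{g_i}\cdot K^{2s}\cdot2Ke^t\le\exp(Cg_i\log k).
\]
So $I_a=0$, which completes the induction.

Finally, $z_u$ is supported on at most $s$ points, and the $\lambda_j$ are distinct at these
points. The $s$ equations \eqref{folded} form a Vandermonde system and force $z_u=0$. This
contradicts $z(j_0)\ne0$.
\end{proof}

\bigskip
\noindent{\bf A zero estimate.}

This part concerns arbitrary integer sequences $y$ on $\ZZ$, and primes play no role in it.
For a polynomial $b(z)=\sum b_iz^i$ write $(b*y)(j)=\sum_ib_iy(j+i)$. Define
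\begin{align*}
G_T(y)&=\{j:\ y\text{ is non-zero somewhere on }[j-T,j+T]\},\\
V_{d,T}(y)&=\mathrm{span}_\CC\{\,j\mapsto j^ay(j+i):\ 0\le a\le d,\ |i|\le T\,\}.
\end{align*}
We call the functions listed here the generators of $V_{d,T}(y)$. They vanish outside
$G_T(y)$. Let $r_{d,T}(y;S)$ be the rank of $V_{d,T}(y)$ on a set $S$, that is, the dimension
of the space of restrictions to $S$. We shall often use that
\begin{equation}\label{nesting}
G_{T'}(b*y)\subseteq G_T(y)\quad\text{and}\quad V_{d,T'}(b*y)\subseteq V_{d,T}(y)
\qquad\text{if }T'+\deg b\le T.
\end{equation}
Our aim is to show that the rank is almost the size of the support, once $y$ has been replaced
by a suitable $c*y$. The parameters are
\begin{gather*}
h=Q^2,\qquad R=\lceil2Q\log k\rceil,\qquad\ell=\lfloor t/A^2\rfloor,\\
N=Q^3A\ell,\qquad\nu=Q^5A\ell,\qquad\Lambda=Q^7A\ell,\qquad
\sigma_i=Q^{8+2i}A\ell,\qquad d_i=Q^{12}A\,(Q^3A)^i.
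\end{gather*}
Let $m$ be the least positive integer with $A^{m-1}\Lambda\ge QW$. Then $m\le M$ and
$A^{m-1}\le A^2QW/t$. Since $W/t\le11\,tk^{-2\xi}$, we obtain
\begin{equation}\label{budget}
d_m\le Q^{3M+13}A^4W/t\le t/Q^2,\qquad\sigma_{m+1}\le t/\sqrt A.
\end{equation}

The first step is that polynomial multipliers can separate distant sets of points.

\begin{lemma}\label{lm:separate}
Let $J_1,J_2,\dots$ be sets of integers that lie in an interval of length $L$ and are at
mutual distance at least $g$, where $1\le g\le L$. Let $J$ be their union. Let $\cF$ be a
family of functions $J\to\ZZ$ bounded by $e^H$, where $H\ge\log(2|J|)$, and let $r_l$ be the
rank of $\cF$ on $J_l$. For $0<\eta<1$, the functions $j^a\varphi(j)$ with $\varphi\in\cF$ and
$0\le a\le CLH/(g\eta)$ have rank at least $(1-\eta)\sum_lr_l$ on $J$.
\end{lemma}
\begin{proof}
Put $\mu=2H/\eta$. By Jackson's theorem, some polynomial $v_l$ of degree $O(L/g)$ is within
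$1/10$ of $\max(0,1-\mathrm{dist}(x,J_l)/g)$ on the interval. Substitute $v=(10v_l+1)/12$ into
the polynomial $v\mapsto\Pr[\mathrm{Bin}(b,v)>b/2]$, where $b=\lceil5\mu\rceil$. By
Hoeffding's inequality, the result is a polynomial $p_l$ of degree $O(\mu L/g)$ that is within
$e^{-\mu}$ of $1$ on $J_l$, and within $e^{-\mu}$ of $0$ on $J\setminus J_l$.

For each $l$ choose $r_l$ functions in $\cF$ and $r_l$ points of $J_l$ that give a
non-singular matrix. Let $\mathbf D$ be the block diagonal matrix with these blocks, of size
$r=\sum r_l$. Its singular values are at most $e^{2H}$, and their product is at least $1$
because $\mathbf D$ has integer entries. Now multiply the functions chosen for $J_l$ by $p_l$,
and evaluate them at all the $r$ chosen points. The resulting matrix differs from $\mathbf D$
by at most $e^{2H-\mu}$ in operator norm. If it has corank $r'$, then $r'$ singular values of
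$\mathbf D$ are at most $e^{2H-\mu}$. Hence $1\le e^{2Hr-\mu r'}$, that is, $r'\le\eta r$.
\end{proof}

Next we treat points near which $y$ satisfies a common linear recurrence. The solution of the
recurrence may change from one point to another.

\begin{lemma}\label{lm:recurrent}
Let $y$ be an integer sequence with $|y|\le e^h$. Let $c$ be a polynomial with $c(0)\ne0$ and
$\deg c\le\nu$, and let $T\ge4\nu$. Let $X$ be a finite set disjoint from $G_T(c*y)$. Then for
each integer $d\ge1$ there is a non-zero $b\in\CC[z]$ with $\deg b\le Ch|X|/d$ and
\[
r_{d,\nu}(y;X+[0,\nu])\ge|X\cap G_T(b*y)|.
\]
\end{lemma}
\begin{proof}
For $j\in X$, the sequence $y$ agrees on $[j-T,j+T+\deg c]$ with a two-sided solution $y_j$ of
$c*y_j=0$. For $X'\subseteq X$ let $b_{X'}$ be the monic polynomial of least degree that
annihilates all the $y_j$ with $j\in X'$. It divides $c$, and $X'$ is disjoint from
$G_T(b_{X'}*y)$. Let $\rho(X')$ be its number of distinct roots. We prove, by induction on
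$|X|$, that some $X'\subseteq X$ satisfies
\begin{equation}\label{peel}
d\rho(X')\le|X'|,\qquad r_{d,\nu}(y;X+[0,\nu])\ge|X\setminus X'|.
\end{equation}

For each root $\omega$ of $b_X$ let $\varphi_\omega=\bigl(b_X/(z-\omega)\bigr)*y$. For
$j\in X$ and $i\in[j,j+\nu]$ we have $\varphi_\omega(i)=\alpha_{j,\omega}\omega^i$, with a
constant $\alpha_{j,\omega}$. For a set $F$ of roots, let $\cN(F)$ be the set of $j\in X$ such
that $\alpha_{j,\omega}\ne0$ for some $\omega\in F$. By the minimality of $b_X$, the set
$\cN(F)$ is non-empty whenever $F$ is.

If $|\cN(F)|\ge d|F|$ for every $F$, take $X'=X$. Otherwise let $F$ be minimal under inclusion
with $|\cN(F)|<d|F|$. Choose integers $0\le n_\omega\le d$, for $\omega\in F$, with sum
$|\cN(F)|$. By the minimality of $F$,
\begin{equation}\label{hall}
|\cN(F')|\ge\sum_{\omega\in F'}n_\omega\qquad\text{for all }F'\subseteq F.
\end{equation}
We claim that the $|\cN(F)|$ functions $j^a\varphi_\omega(j)$, with $\omega\in F$ and
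$0\le a<n_\omega$, are linearly independent on $X+[0,\nu]$. Suppose instead that
$\sum_{\omega\in F'}q_\omega\varphi_\omega$ vanishes there, where $\emptyset\ne F'\subseteq F$
and the $q_\omega$ are non-zero polynomials with $\deg q_\omega<n_\omega$. Consider the
polynomial
\[
\Delta(j)=\det\bigl(q_\omega(j+i)\,\omega^i\bigr)_{0\le i<|F'|,\ \omega\in F'}.
\]
Its coefficient in degree $\sum\deg q_\omega$ is a non-zero multiple of a Vandermonde
determinant. So $\Delta$ is non-zero, of degree less than $\sum_{F'}n_\omega$. For each
$j\in\cN(F')$, the non-zero vector $(\alpha_{j,\omega}\omega^j)_{\omega\in F'}$ is in the
kernel of the matrix, and so $\Delta(j)=0$. This contradicts \eqref{hall} and proves the
claim.

These functions vanish on $(X\setminus\cN(F))+[0,\nu]$. The rank on $X+[0,\nu]$ therefore
exceeds the rank on that smaller set by at least $|\cN(F)|$. The induction hypothesis for
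$X\setminus\cN(F)$ now gives \eqref{peel}.

Take $b=b_{X'}$. It remains to show that $\deg b\le Ch\rho(X')$. Consider the functions
$i\mapsto y(j+s+i)$ on $[0,3\nu)$, for $j\in X'$ and $0\le s<\nu$. They are integer valued and
bounded by $e^h$, and they span the solution space of the recurrence $b$. Hence they have rank
$\deg b$ on each of $[0,\nu)$ and $[2\nu,3\nu)$. By Lemma~\ref{lm:separate} with $\eta=1/4$,
their products with polynomials of degree at most $Ch$ have rank at least $\frac32\deg b$. But
these products are exponential polynomials in which the multiplicity of each root of $b$ has
grown by at most $Ch$. So they lie in a space of dimension at most $\deg b+Ch\rho(X')$, and
the bound follows.
\end{proof}

We also need to filter a sequence until further filtering hardly reduces its support, while
keeping its values small.

\begin{lemma}\label{lm:filter}
Let $S\subseteq[0,k]$, $\sigma\ge N$ and $T\ge3(R+1)\sigma$. Let $y$ be an integer sequence
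with $k^R\sup|y|\le e^h$. Then there are $c\in\ZZ[z]$, with $c(0)\ne0$ and $\deg c\le\nu$, and
an integer $T'\in[T-3R\sigma,\,T-\deg c]$ with the following properties. The sequence $u=c*y$
satisfies $|u|\le k^R\sup|y|$, and
\begin{equation}\label{stable}
|S\cap G_{T'-2\sigma}(b*u)|\ge(1-1/Q)\,|S\cap G_{T'}(u)|
\end{equation}
for every non-zero $b\in\CC[z]$ of degree at most $2A\ell$.
\end{lemma}
\begin{proof}
Start with $c=1$ and $T'=T$, and suppose that \eqref{stable} fails for some $b$. Consider the
integer vectors $(u(i),\dots,u(i+N))$ for which $b*u$ vanishes on $[i,i+N-\deg b]$. They span
a space of dimension at most $\deg b\le2A\ell$. Choose a basis from among them. A vector in
$\{0,1\}^{N+1}$ has at most $(2(N+1)e^h+1)^{2A\ell}<2^{N+1}$ possible lists of inner products
with this basis. So some non-zero vector with entries $0,\pm1$ is orthogonal to the whole
space.

Read this vector as a polynomial, and divide it by a power of $z$ to obtain $c'$ with
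$c'(0)\ne0$ and $\deg c'\le N$. If $b*u$ vanishes on an interval, then $c'*u$ vanishes on the
same interval with $N$ points removed at each end. Hence
$G_{T'-3\sigma}(c'*u)\subseteq G_{T'-2\sigma}(b*u)$. Replace $c$ by $cc'$ and $T'$ by
$T'-3\sigma$. This multiplies $\sup|u|$ by at most $k$, and $|S\cap G_{T'}(u)|$ by less than
$1-1/Q$. After $R$ such steps the latter number would be $0$, and then \eqref{stable} holds.
So the process stops within $R$ steps. Finally, $RN\le\nu$.
\end{proof}

We combine these lemmas by an induction on scales. Let $\cS_0$ consist of the sets contained
in an interval of length $\Lambda$. Let $\cS_{i+1}$ consist of the sets $S$ for which there is
an integer $L\ge\Lambda$ such that $S$ lies in an interval of length $AL$, and
$S\cap J\in\cS_i$ for every interval $J$ of length $L$. Each class is closed under taking
subsets. Members of $\cS_i$ have at most $A^i\Lambda$ elements, and every interval of length
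$A^i\Lambda$ belongs to $\cS_i$.

\begin{lemma}\label{lm:scales}
Let $0\le i\le m$, let $S\subseteq[0,k]$ belong to $\cS_i$, and let $T\ge2\sigma_i$. For every
integer sequence $y$ with $|y|\le\exp(h/2^i)$ there is a non-zero $b\in\CC[z]$ with
$\deg b\le\ell$ and
\[
r_{d_i,T}(y;S+[0,\nu])\ge\Bigl(1-\frac{3i+2}Q\Bigr)\,|S\cap G_{T-\sigma_i}(b*y)|.
\]
\end{lemma}
\begin{proof}
We shall cut $\ZZ$ into consecutive intervals of a given length $L$, and discard the last
$\lfloor L/Q\rfloor$ points of each. Call the remaining intervals \emph{cells}. By averaging
over the position of the cuts, we can arrange that at most a fraction $1/Q$ of any one
prescribed finite set is discarded.

Let $i=0$. Suppose first that, for some interval $J$ of length $\ell$, the vectors
$(y(j+l))_{|l|\le T}$ with $j\in J\cap S\cap G_T(y)$ are linearly dependent. The dependence
gives $b\ne0$ of degree less than $\ell$ such that $b*y$ vanishes within distance $T$ of
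$\min J$. All of $S$ is within $\Lambda+\ell\le\sigma_0$ of $\min J$. Thus
$S\cap G_{T-\sigma_0}(b*y)$ is empty, and we are done.

Otherwise $V_{0,T}(y)$ has rank $|J\cap S\cap G_T(y)|$ on $J\cap S$, for every such $J$. Form
cells with $L=\ell$ and prescribed set $S\cap G_T(y)$. Apply Lemma~\ref{lm:separate} to their
intersections with $S$, with $H=h$ and $\eta=1/Q$. The degree needed is at most
$C\Lambda hQ^2/\ell\le d_0$, so the lemma holds with $b=1$.

Now assume the statement for $i$, and let $S,T,y$ satisfy the hypotheses for $i+1$. Apply
Lemma~\ref{lm:filter} with $\sigma=\sigma_i$ to obtain $c$, $T'$ and $u=c*y$. Then
$T'\ge T-\sigma_{i+1}\ge\sigma_{i+1}$ and $|u|\le\exp(h/2^i)$. Split $S$ into
\[
G=S\cap G_{T'}(u)\qquad\text{and}\qquad X=S\setminus G.
\]

We first find rank on $G$. Take $L$ from the definition of $\cS_{i+1}$, and form cells with
prescribed set $G$. Let $S_1,S_2,\dots$ be the non-empty intersections of $S$ with the cells.
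There are at most $A+1$ of them, and they belong to $\cS_i$. The induction hypothesis gives
non-zero polynomials $b_l$ of degree at most $\ell$ with
\[
r_{d_i,T'-\nu}(u;S_l+[0,\nu])\ge\Bigl(1-\frac{3i+2}Q\Bigr)\,
|S_l\cap G_{T'-\nu-\sigma_i}(b_l*u)|.
\]
The product $b^*=\prod b_l$ has degree at most $2A\ell$, and $\nu+2A\ell\le\sigma_i$. By
\eqref{nesting}, the set $G_{T'-2\sigma_i}(b^**u)$ is contained in $G_{T'}(u)$ and in every
$G_{T'-\nu-\sigma_i}(b_l*u)$. So \eqref{stable} and the choice of the cells give
\[
\sum_l|S_l\cap G_{T'-\nu-\sigma_i}(b_l*u)|\ge(1-2/Q)\,|G|.
\]
The sets $S_l+[0,\nu]$ lie in an interval of length $2AL$. They are at mutual distance at
least $L/(2Q)$, because $L\ge\Lambda=Q^2\nu$. On these sets the generators of
$V_{d_i,T'-\nu}(u)$ are bounded by $\exp(2d_i\log k)$. Apply Lemma~\ref{lm:separate} to the
generators, with $\eta=1/Q$. Since $d_i+CAQ^2d_i\log k\le d_{i+1}$, we obtain
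\begin{equation}\label{onG}
r_{d_{i+1},T'-\nu}(u;S+[0,\nu])\ge\Bigl(1-\frac{3i+5}Q\Bigr)|G|.
\end{equation}

On $X$ we use Lemma~\ref{lm:recurrent}, with $T'$ in place of $T$ and $d=d_{i+1}$. It gives
$b\ne0$ with $\deg b\le ChA^{i+1}\Lambda/d_{i+1}\le\ell$ and
\begin{equation}\label{onX}
r_{d_{i+1},T}(y;X+[0,\nu])\ge|X\cap G_{T'}(b*y)|.
\end{equation}
The space $V_{d_{i+1},T'-\nu}(u)$ is contained in $V_{d_{i+1},T}(y)$, and its members vanish
on $X+[0,\nu]$. Hence $r_{d_{i+1},T}(y;S+[0,\nu])$ is at least the sum of the ranks in
\eqref{onG} and \eqref{onX}. Finally,
\[
|G|+|X\cap G_{T'}(b*y)|\ge|S\cap G_{T'}(b*y)|\ge|S\cap G_{T-\sigma_{i+1}}(b*y)|,
\]
which completes the induction.
\end{proof}

This is the form in which the zero estimate will be used.

\begin{corollary}\label{cor:zero}
Let $S\subseteq[0,k]$ be a union of two intervals, each of length at most $QW$. Let
$T\ge2\sigma_{m+1}$, and let $y$ be an integer sequence with $|y|\le\exp(h/2^{M+1})$. Then
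there are $c\in\ZZ[z]$ with $c(0)\ne0$ and an integer $T'\in[T-\sigma_{m+1},\,T-\deg c]$ such
that $u=c*y$ satisfies $|u|\le k^R\sup|y|$ and
\[
r_{d_m,T'}(u;S+[0,\nu])\ge(1-C/Q)\,|S\cap G_{T'}(u)|.
\]
\end{corollary}
\begin{proof}
We first check that $S\in\cS_m$. Let $L'$ be the length of the shortest interval containing
$S$, and put $L=\max(\Lambda,\lceil L'/A\rceil)$. Let $J$ be an interval of length $L$. If $J$
meets only one of the two parts of $S$, then $S\cap J$ lies in an interval of length $QW$. If
$J$ meets both, then $L'\le2QW+L$, and so $L\le\max(\Lambda,QW)$. In either case $S\cap J$
lies in an interval of length $A^{m-1}\Lambda$, so it belongs to $\cS_{m-1}$.

Now apply Lemma~\ref{lm:filter} with $\sigma=\sigma_m$. Then apply Lemma~\ref{lm:scales} to
$u$ and $T'$, with $i=m$, and use \eqref{stable}.
\end{proof}

\bigskip
\noindent{\bf Crossing a prime gap.}

From now on $T=\lfloor t/10\rfloor$, and sequences on $\{0,\dots,K\}$ are extended to $\ZZ$ by
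zero. We recall Siegel's lemma: a system of $a$ homogeneous linear equations in $r>a$
unknowns, with integer coefficients bounded by $B\ge1$, has a non-zero integer solution
bounded by $(rB)^{a/(r-a)}$.

\begin{lemma}\label{lm:cross}
Let $3k/4\le K\le k$ and $0\le w\le K/2$. Let $x$ be an integer sequence on $\{0,\dots,K\}$
with $\deg x\le K-t/2$ and $|x|\le\exp(Q^{3/2})$, which vanishes at all depths less than $w$.
Then there is $c\in\ZZ[z]$, with $c(0)\ne0$ and $\deg c\le T$, such that
$|c*x|\le k^{CR}\max|x|$ and $c*x$ vanishes at all depths in $[T,\,w+W-T]$.
\end{lemma}
\begin{proof}
Put $v=\lceil4/\gamma\rceil+1$ and $w_0=\max(T,w-T)$. For $0\le i\le v$, let $S_i$ be the set
of points with depth in $[w_0,\,w+(v+1-i)W]$. Each $S_i$ is a union of two intervals of length
at most $QW$.

Start with $u_0=x$ and $T_0=T$. For $i=0,\dots,v-1$, apply Corollary~\ref{cor:zero} to $S_i$,
$T_i$ and $u_i$, and call the outcome $T_{i+1}$ and $u_{i+1}$. The hypotheses hold at each
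step. Indeed $T_i\ge T-v\sigma_{m+1}>t/20$ by \eqref{budget}, and
$|u_i|\le k^{vR}\max|x|\le\exp(h/2^{M+1})$. We have $u_i=c_i*x$, with $c_i(0)\ne0$ and
$\deg c_i\le T-T_i$. By \eqref{nesting}, the sets $G^{(i)}=G_{T_i}(u_i)$ decrease as $i$
grows. We claim that
\begin{equation}\label{shrink}
|S_{i+1}\cap G^{(i+1)}|\le\max\bigl(k^{-\gamma/4}\,|S_i\cap G^{(i+1)}|,\ t/20\bigr).
\end{equation}

Suppose that \eqref{shrink} fails. Write $G=G^{(i+1)}$, $g=|S_i\cap G|$ and
$S^+=S_i+[0,\nu]$. Then $g>t/20$, so $|S^+\setminus S_i|\le2\nu\le g/Q$. Apply
Lemma~\ref{lm:cantor} with $K_1=K-2T$ in place of $K$. By averaging, there is an outcome $E$
for which the set
\[
E'=\{j\in S_{i+1}\cap G:\ \mathrm{depth}(j)-T\in E\}
\]
has at least $k^{-\gamma/4}|S_{i+1}\cap G|\ge k^{-\gamma/2}g$ elements.

Let $r$ be the rank of $V_{d_m,T_{i+1}}(u_{i+1})$ on $S^+$, and choose $r$ generators that are
independent on $S^+$. They vanish outside $G$, and on $[0,2k]$ they are bounded by
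$\exp(2d_m\log k)$. By Corollary~\ref{cor:zero} we have $(1-C/Q)g\le r\le2g$. We look for an
integer combination $y$ of the chosen generators that vanishes on $S^+\setminus E'$. The
number of conditions is at most
\[
|S^+\cap G|-|E'|\le r+Cg/Q-|E'|\le r-|E'|/2.
\]
By Siegel's lemma and \eqref{budget}, there is such a $y$, not identically zero on $S^+$, with
\[
|y|\le\exp(Ck^{\gamma/2}d_m\log k)\le e^t\qquad\text{on }[0,K].
\]

Since $y\in V_{d_m,T}(x)$, its restriction to $[T,K-T]$ has degree at most
$K-t/2+d_m\le K_1-t/4$. For the same reason, $y$ vanishes at the depths in $[T,w_0)$. So a
point of least depth in the support of this restriction lies in $E'\subseteq S_{i+1}$. All
points that are deeper by at most $W$ lie in $S_i$, where $y$ is supported on $E'$. After
translating $[T,K-T]$ to $[0,K_1]$, this contradicts Lemma~\ref{lm:cantor}. Thus
\eqref{shrink} holds.

Since $v\gamma/4>1$, repeated use of \eqref{shrink} gives $|S_v\cap G^{(v)}|\le t/20<T_v$. Let
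$j$ have depth in $[T,w+W-T]$, and suppose that $u_v(j)\ne0$. Then $j\in G_T(x)$, so its depth
is at least $w_0$. The point $j$ and the next $T_v$ points in the direction of $K/2$ all lie
in $S_v\cap G^{(v)}$; here we use that $w_0\le K/2-T$. This is impossible. So $c=c_v$ has the
required properties.
\end{proof}

\bigskip
\noindent{\bf Extending the vanishing to the whole interval.}

We can now prove Theorem~\ref{th:poly}. Apply Lemma~\ref{lm:cross} to the values of $P$, with
$K=k$ and $w=0$, and let $c$ be the polynomial it gives. Put $K=k-2T$ and
\[
x(j)=\sum_ic_iP(T+j+i)\qquad(0\le j\le K).
\]
This is an integer sequence with $\deg x\le k-t\le K-t/2$ and
$|x|\le k^{CR}H\le\exp(Q^{3/2})$. It vanishes at all depths up to $W-2T$, and $W-2T\ge2T$.

Suppose that $x\ne0$, and let $w\ge2T$ be the least depth of a point in its support. Apply
Lemma~\ref{lm:cross} to $x$ and $w$, obtaining a polynomial $c'$. If $x(w)\ne0$, then
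$(c'*x)(w-\deg c')$ is the leading coefficient of $c'$ times $x(w)$, which is not zero. If
$x(K-w)\ne0$, then $(c'*x)(K-w)=c'(0)\,x(K-w)\ne0$. In both cases $c'*x$ is non-zero at a
point with depth in $[T,w]$, contrary to the lemma.

Hence $x=0$, and $c*P=0$ as a polynomial. Write $c=(z-1)^a\tilde c$ with $\tilde c(1)\ne0$.
Applying $\tilde c$ preserves the degree of a polynomial, so the $a$-th difference of $P$
vanishes. Therefore $d=\deg P$ is less than $T\le\sqrt k$.

If $d\ge1$, put $s=\lfloor k/d\rfloor$. The $d$-th difference of $P$ with step $1$ is a
non-zero integer, and the $d$-th difference with step $s$ is $s^d$ times that integer. The
latter difference is at most $2^dH$ in absolute value. So $H\ge(s/2)^d\ge k^{d/3}$.

Theorems~\ref{th:poly} and~\ref{th:main} are now proved. Together with Theorem~\ref{th:gap}
and Fact~\ref{fact:learn} they give:

\begin{corollary}
Symmetric $k$-juntas can be learned exactly from uniform examples, with confidence $1-\delta$,
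in time
\[
n^{k^{0.2625+o(1)}}\cdot\poly(2^k,n,\log(1/\delta)).
\]
The exponent of $n$ can be replaced by $k^{1/4+o(1)}$ under the Riemann hypothesis, and by
$O(\log^2k)$ under Cram\'er's conjecture.
\end{corollary}

\section{Discussion}

Whether $\tau(k)$ is bounded remains open. By Theorem~\ref{th:gap}, a family of symmetric
functions with more than polylogarithmic correlation immunity, other than the trivial ones,
would disprove Cram\'er's conjecture. An unconditional bound of $k^{o(1)}$ is the natural next
goal.

Our method has about $t^2$ polynomials at its disposal, and it needs enough of them to cancel
the unknown values across one prime gap. An exponent below $1/4$ would therefore require
either primes in all intervals of length $x^\theta$ for some $\theta<1/2$, or a larger supply
of operators that nearly preserve both the degree and the size of the values. We have used
only that the values are small integers. It would be interesting to know whether the identity
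$f^2=f$ can provide more.

\end{document}
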